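\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\dd}{{\rm d}}
\newcommand{\tr}{\mathop{\rm tr}}

\begin{document}

\title{Exact Super-Roughening and Non-Gaussian Cumulants of Crystalline Surfaces with a Disordered Substrate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the long distance behavior of all cumulants of the height difference of a crystalline surface on a disordered substrate. For the ground state of the discrete Gaussian model we prove that the variance grows as $\log^2r/(8\pi^2)$ and that the Binder cumulant decays as $15\zeta(3)/(2\log^3r)$. For a version of the model with suitably chosen short range couplings we prove the corresponding formulae at every $0<T<T_c$. The amplitude of $\log^2 r$ is then $(1-T^2/T_c^2)^2/(8\pi^2)$.
\end{abstract}

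\section{Introduction}

A crystal growing on a disordered substrate is commonly described by the disordered discrete Gaussian model ({\sc ddg}), the infinite coupling limit of the $2D$ random phase Sine-Gordon model ({\sc rpsg}) \cite{co,ton}. The same theory is used for planar arrays of pinned flux lines \cite{hwa}.

The renormalization group (RG) predicts a super-rough low temperature phase, while the Gaussian variational approximation \cite{gia} does not. Simulations favor the RG \cite{mar}. In particular Coluzzi, Marinari and Ruiz-Lorenzo \cite{cmr} found numerically that the fourth cumulant of the height difference grows like $\log r$, which no Gaussian Ansatz can reproduce. The controlled analytic results obtained since then are expansions around $T_c$. To our knowledge super-roughness of the {\sc ddg} has not been proved at any temperature: see \cite{gs} for a logarithmic lower bound at high $T$, and \cite{dhp} for a discussion.

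Here we prove both super-roughness and the logarithmic growth of the higher cumulants, with exact amplitudes and without replicas. At $T=0$ we treat the {\sc ddg} itself. At $T>0$ we treat a {\sc ddg} with modified couplings.

The surface lives on $V=\{-L,\dots,L\}^2$, with free boundary conditions, and its Hamiltonian is
\be
{\cal H}=\frac\kappa2\sum_{<xy>}(\phi_x-\phi_y)^2\ ,\qquad \phi_x=d_x+\eta_x\ .
\label{ddg}
\ee
The $d_x$ are integers, taken modulo a global shift, and the quenched $\eta_x$ are independent and uniform in $(-\frac12,\frac12]$. We write $\langle\cdots\rangle$ for the thermal average and an overline for the disorder average, and we set
\be
\Delta=\phi_{\bf 0}-\phi_{\bf r}\ ,\qquad C(r)=\overline{\langle\Delta^2\rangle}\ ,\qquad
T_c=\frac\kappa\pi\ ,\qquad t=\frac T{T_c}=1-\tau\ .
\ee
Below $T_c$ the RG gives $(2\pi)^2C\simeq A\log^2r$, with $A=2\tau^2$ at one loop \cite{cld} and $A=2\tau^2-2\tau^3+O(\tau^4)$ at two loops \cite{per,rlw}.

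Simulations of a dimer model agree with the two loop result up to $\tau\approx0.5$ \cite{per}. The authors of \cite{per} also plotted $2\tau^2(1-\tau/2)^2$, as one of several possible guesses having the right expansion. We will see that this guess is exact. Ground state computations on related solid-on-solid models gave $A=0.51$, $0.57$ and $0.39$ \cite{zms,rb,sksr}, and functional RG estimates at $T=0$ gave $0.29$ and $0.88$ \cite{lds}.

\section{The Binder Parameter}

Let $c_N(r)$ be the cumulants of $\Delta$, defined by $\log\overline{\langle e^{s\Delta}\rangle}=\sum_Nc_Ns^N/N!$. The odd ones vanish by symmetry, and $c_2=C$. The quantities measured in \cite{cmr} are
\be
D(r)=3C^2-\overline{\langle\Delta^4\rangle}=-c_4\ ,\qquad B(r)=\frac{D}{2C^2}\ .
\ee
The slope of $D$ versus $\log r$ was left there as an unknown function of $T$. Le Doussal, Ristivojevic and Wiese \cite{lrw} later obtained it to leading order, finding for $n\ge2$
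\be
(2\pi)^{2n}c_{2n}\simeq\left[2(-1)^{n+1}(2n)!\,\zeta(2n-1)\,\tau^2+O(\tau^3)\right]\log r\ .
\label{lrw}
\ee

Our couplings for $T>0$ are defined as follows. Center a disc of radius $\rho<\frac12$ at each site of $V$. Let $h$ be the bounded harmonic function outside the discs that equals $\phi_x$ on disc $x$, and define the capacitance matrix $M$ by
\be
(\phi,M\phi)=\int|\nabla h|^2=\frac12\sum_{x,y}|M_{xy}|\,(\phi_x-\phi_y)^2\ .
\ee
In the bulk these couplings decay exponentially, since a Brownian path is absorbed by the discs at a positive rate. We show in section 5 that at long wavelengths $M$ is $1/t(\rho)$ times the Laplacian, and that $t(\rho)$ takes every value in $(0,1)$. Given $0<T<T_c$ we choose $\rho$ with $t(\rho)=T/T_c$ and set
\be
{\cal H}=\frac{\kappa t}2\,(\phi,M\phi)\ ,\qquad\phi_x=d_x+\eta_x\ .
\label{disc}
\ee
This model has the same variables, the same disorder and the same stiffness $\kappa$ as (\ref{ddg}).

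\medskip\noindent{\bf Theorem.} {\em Consider either the ground state of (\ref{ddg}), with $t=0$, or the model (\ref{disc}), with $0<t<1$. Every cumulant has a limit as $L\to\infty$. As $r=|{\bf r}|\to\infty$ these limits satisfy}
\be
C(r)=\frac{(1-t^2)^2}{8\pi^2}\log^2r+O(\log r)\ ,
\label{main2}
\ee
\be
c_N(r)=\left[\frac{4\,N!\,\zeta(N-1)}{(2\pi i)^N}\,b_N(t)+o(1)\right]\log r\ ,\qquad N=4,6,\dots,
\label{mainN}
\ee
{\em where $\sum_Nb_N(t)x^N=\sqrt{(1+x)(1+t^2x)}$.}
\medskip

Since $b_4=-(1-t^2)^2(5+6t^2+5t^4)/128$, we obtain
\be
D(r)\simeq\frac{3\zeta(3)}{64\pi^4}(1-t^2)^2(5+6t^2+5t^4)\log r\ ,
\label{Dr}
\ee
\be
B(r)\simeq\frac{3\zeta(3)}2\,\frac{5+6t^2+5t^4}{(1-t^2)^2\,\log^3r}\ .
\ee
It also follows that all the moments of $\Delta/\sqrt C$ tend to those of a standard Gaussian.

In both cases the proof expresses $\overline{\langle e^{s\Delta}\rangle}$ through a determinant, so that each cumulant is a finite sum of one loop integrals. We estimate such integrals first.

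\section{One Loop Integrals}

We write $\int_k$ for $\int\dd^2k/(2\pi)^2$ over the Brillouin zone, and $|k|$ for the distance to $2\pi\mathbb Z^2$. Let $Q=\delta_{\bf 0}-\delta_{\bf r}$, so that $\Delta=(Q,\phi)$. Let $u$ solve $Mu=Q$, where for (\ref{ddg}) $M$ is the graph Laplacian. In infinite volume we will have
\be
\hat u(p)=G(p)\,(1-e^{-ip\cdot{\bf r}})\ ,\qquad G(p)=\frac{G_*}{|p|^2}\left(1+O(|p|^{1/2})\right).
\label{uhat}
\ee
For $F$ independent of ${\bf r}$, consider
\be
X_N=\int_k\int_{p_1}\!\!\cdots\int_{p_{N-1}}F(k;p)\prod_{a=1}^N\hat u(p_a)\ ,\qquad p_1+\dots+p_N=0\ .
\ee
For $R\subset\{1,\dots,N\}$ put $p_R=\sum_{a\in R}p_a$, and let $\delta=\min_R|k+p_R|$.

\medskip\noindent{\bf Lemma.} {\em (i) Let $N=2$. Suppose that $F$ is bounded and that, for $|k|>2|p|$,
\be
F=\lambda\,\frac{(k\times p)^2}{|k|^4}+O\left(\frac{|p|^3}{|k|^3}+\frac{|p|^2}{|k|^{3/2}}\right).
\label{hyp2}
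\ee
Then $X_2=\lambda G_*^2\log^2r/(8\pi^2)+O(\log r)$.

(ii) Let $N\ge4$ be even. Suppose that $F(\epsilon k;\epsilon p)\to F_\infty(k;p)$ almost everywhere as $\epsilon\to0$, and that
\be
|F|\lesssim\prod_a\min(1,|p_a|/\delta)\ .
\label{hypN}
\ee
Then $X_N=(2Y+o(1))\log r$, where, with the $p_a$ ranging over the plane,}
\be
Y=\int_{1\le|k|\le e}\int_{p_1}\!\!\cdots\int_{p_{N-1}}F_\infty\prod_a\frac{G_*}{|p_a|^2}\ .
\label{Y}
\ee

\noindent{\em Proof.} (i) The region $|k|\le2|p|$ and the error terms contribute $O(|p|^2)$ to $\int_kF$. Hence $\int_kF=\frac\lambda{4\pi}|p|^2\log\frac1{|p|}+O(|p|^2)$, and
\[
X_2=\frac{\lambda G_*^2}{4\pi^2}\int_0^1\left(1-J_0(pr)\right)\log\frac1p\,\frac{\dd p}p+O(\log r)\ .
\]
The last integral is $\frac12\log^2r+O(\log r)$.

(ii) Let $P=\max_a|p_a|$. We split the $k$ integral according to the set $R$ that realizes $\delta$, and use $\min(1,y)\le y^{1/N}$ where $\delta\le P$ and $\min(1,y)\le y$ elsewhere. This gives
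\be
\int_k|F|\lesssim P^2\prod_a(|p_a|/P)^{1/N}\ .
\label{dom}
\ee
Now eliminate the largest momentum by means of $\sum p_a=0$. By (\ref{dom}) the integral of $|F|\prod|p_a|^{-2}$ over a shell $\epsilon\le P\le e\epsilon$ is bounded uniformly in $\epsilon$. The shells with $\epsilon<1/r$ carry an extra factor $(\epsilon r)^N$ from (\ref{uhat}), and add up to $O(1)$.

There remain $\log r+O(1)$ shells. In each of them we rescale all momenta by $\epsilon$. By dominated convergence the rescaled $F\prod G(p_a)$ tends in $L^1$ to the integrand of (\ref{Y}) as $\epsilon\to0$. Moreover $\prod_a(1-e^{-i\epsilon p_a\cdot{\bf r}})$ equals $2$ plus terms $\pm e^{-i\epsilon p_R\cdot{\bf r}}$ with $R$ proper and nonempty. By the Riemann-Lebesgue lemma these terms drop out as $\epsilon r\to\infty$. So when $\epsilon\to0$ and $\epsilon r\to\infty$ a shell contributes twice the limiting integral over $1\le P\le e$. The limiting measure is invariant under a common dilation of all momenta, and this domain can therefore be replaced by $1\le|k|\le e$. $\Box$

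\section{Results at Zero Temperature}

We regard $\nabla\phi$ as a vector in the space of flows on the bonds $\ell$ of $V$, with scalar product $(j,j')=\sum_\ell j_\ell j'_\ell$. The ground state is the shortest vector of $\nabla\eta+\nabla\mathbb Z^V$, and $\nabla\eta$ is uniform modulo the lattice $\nabla\mathbb Z^V$. Thus $\nabla\phi$ is {\em uniformly distributed in the Voronoi cell} of this lattice.

Such cells and their tilings by spanning trees are known in combinatorics \cite{bhn,abks,yuen}, and de Jong and Shokrieh \cite{djs} used a tiling of this kind to compute their second moment. We derive the planar version that we need.

\paragraph{The tiling.} Given a spanning tree ${\cal T}$ of $V$, the bonds not in ${\cal T}$ are crossed by a spanning tree of the dual graph. We orient the dual tree towards the exterior, so that every plaquette $v$ has a successor $v^+$. Let $\ell(v,v')$ be the bond between $v$ and $v'$, oriented with $v$ on its left. Define the cube
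\be
{\cal C}_{\cal T}=\left\{j:\ |j_\ell|<\tfrac12\ \mbox{ for }\ell\in{\cal T},\quad j_{\ell(v,v^+)}=\tfrac12\ \mbox{ for all }v\right\},
\ee
and let $\Pi$ be the orthogonal projection onto gradients. The sets $\Pi{\cal C}_{\cal T}$ tile the Voronoi cell, for three reasons.

First, they lie in the cell, since for integer $d$ one has $|(\Pi j,\nabla d)|\le\frac12\sum|\nabla d|\le\frac12\|\nabla d\|^2$.

Second, they are disjoint. If $j\in{\cal C}_{\cal T}$ and $j'\in{\cal C}_{{\cal T}'}$ have the same projection, then $(j-j')_{\ell(v,v')}=\psi_v-\psi_{v'}$, with $\psi=0$ outside the box. The function $\psi$ cannot increase along the arrows of ${\cal T}$, so $\psi\ge0$. It cannot decrease along those of ${\cal T}'$, so $\psi\le0$. Hence $j=j'$ and ${\cal T}={\cal T}'$.

Third, the volumes match. Take as coordinates of $\Pi j$ the values of ${\rm div}\,j$ at all sites but one. Each $\Pi{\cal C}_{\cal T}$ has volume $1$, because the incidence matrix of a tree is unimodular. The volume of the cell is the determinant of the reduced Laplacian, which is the number of spanning trees.

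So $\nabla\phi$ has the law of $\Pi j$, with ${\cal T}$ a uniform spanning tree and $j$ uniform in ${\cal C}_{\cal T}$.

\paragraph{The determinant.} Put $I=\nabla u$, so that $\Delta=(I,\nabla\phi)=(I,j)$, and let $\sigma(y)=\frac2y\sinh\frac y2$. Given ${\cal T}$, the average of $e^{s\Delta}$ is
\[
\prod_\ell\sigma(sI_\ell)\prod_vw(sI_{\ell(v,v^+)})\ ,\qquad w(y)=\frac{e^{y/2}}{\sigma(y)}=\frac y2\coth\frac y2+\frac y2\ .
\]
By the directed matrix-tree theorem, the sum over ${\cal T}$ of the second product is the determinant of $({\cal L}_s\chi)_v=\sum_{v'}w(sI_{\ell(v,v')})(\chi_v-\chi_{v'})$, with $\chi=0$ outside the box. Since $I$ sums to zero around each plaquette, a summation by parts gives
\be
(\psi,{\cal L}_s\chi)=\sum_\ell\frac{sI_\ell}2\coth\frac{sI_\ell}2\,\nabla_\ell\psi\,\nabla_\ell\chi-s\sum_xu_x\,(\tilde\nabla\psi\times\tilde\nabla\chi)_x\ .
\label{form}
\ee
Here $\nabla_\ell$ is the difference across $\ell$. If $1,2,3,4$ are the NE, NW, SW, SE plaquettes at $x$, then $\tilde\nabla\psi=\frac12(\psi_1-\psi_2-\psi_3+\psi_4,\ \psi_1+\psi_2-\psi_3-\psi_4)$.

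With respect to the scalar product $(\psi,{\cal L}_0\chi)$, the two sums in (\ref{form}) define operators $1+E_s$ and $K$, with $E_s=O(s^2)$ and $K$ antisymmetric. We have proved that
\be
\overline{e^{s\Delta}}=\det(1+E_s-sK)\,\prod_\ell\sigma(sI_\ell)\ .
\label{det0}
\ee
On the infinite lattice $1/G(k)=4-2\cos k_1-2\cos k_2$, so $G_*=1$. The Fourier kernel of $K$ is $\hat u(k-k')\;n(k)\times n(k')$, where
\be
n(k)=2\sqrt{G(k)}\left(\sin\frac{k_1}2\cos\frac{k_2}2,\ \cos\frac{k_1}2\sin\frac{k_2}2\right)=\frac k{|k|}+O(|k|^2)\ .
\ee
The gradient of the remainder is $O(|k|)$. Thus $|n(k)\times n(k+p)|\lesssim\min(1,|p|/|k|)$, and the square of this product satisfies (\ref{hyp2}) with $\lambda=1$. In particular $K$ is Hilbert-Schmidt. Also $E_s$ is trace class, because $\sum I_\ell^2<\infty$.

\paragraph{The limit $L\to\infty$.} Fix ${\bf r}$, and let $u_L$ and $u$ be the finite and infinite volume potentials. On $V$ the difference $u_L-u$ is generated by boundary charges of size $O(L^{-2})$ and zero sum. They can be carried along the boundary by a flow of size $O(1/L)$, so Thomson's principle gives
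\be
\|\nabla(u_L-u)\|_V^2=O(1/L)\ .
\label{conv}
\ee
The form of $K$ also equals $\frac12\sum_\ell I_{\ell(v,v')}(\psi_v+\psi_{v'})(\chi_{v'}-\chi_v)$, and the diagonal of ${\cal L}_0^{-1}$ is $O(\log L)$. Hence $\|K\|_{\rm HS}^2\lesssim\|I\|^2\log L$, and by (\ref{conv}) we can replace $u_L$ by $u$. After this replacement $K$ and $E_s$ are compressions of the infinite volume operators, and converge in Hilbert-Schmidt and trace norm respectively. As $\tr K=0$, every Taylor coefficient of the logarithm of (\ref{det0}) converges.

\paragraph{The cumulants.} The current obeys $|I_\ell|\lesssim1/(1+{\rm dist}(\ell,\{{\bf 0},{\bf r}\}))$. So $\sum I_\ell^2=(Q,u)=O(\log r)$, and $\sum|I_\ell|^N=O(1)$ for $N>2$. At second order (\ref{det0}) gives $C=-\tr K^2+O(\log r)$, and part (i) of the Lemma yields (\ref{main2}).

For even $N\ge4$, part (ii) gives $\tr K^N=(2Y+o(1))\log r$. The Schatten norm of $K$ therefore satisfies $\|K\|_N^N=O(\log r)$. The coefficient of $s^{2m}$ in $E_s$ has bounded Schatten norm of index $N/2m$. By H\"older's inequality every term of order $s^N$ that contains $E_s$ is $o(\log r)$, and only $-s^N\tr K^N/N$ matters.

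To find $Y$ we write $k=e^{y+i\vartheta}$. The limiting kernel $(2\pi)^{-2}\,k\times k'/(|k||k'||k-k'|^2)$ becomes, up to a sign, the convolution on the cylinder with
\[
\frac1{(2\pi)^2}\,\frac{\sin\vartheta}{2\cosh y-2\cos\vartheta}=\frac1{(2\pi)^2}\sum_{m\ge1}e^{-m|y|}\sin m\vartheta\ .
\]
This function belongs to $L^1\cap L^{4/3}$, and its Fourier transform is $m/[2\pi i(m^2+\nu^2)]$, with $m\in\mathbb Z$ and $\nu\in\mathbb R$. The number $Y$ is its $N$-th convolution power at the origin. Setting $s=2\pi iq$, we see that $-s^NY/N$ is the term of order $q^N$ in
\be
\sum_{m\ne0}\int\frac{\dd\nu}{2\pi}\log\left(1-\frac{qm}{m^2+\nu^2}\right)=\sum_{m\ne0}\left(\sqrt{m(m-q)}-|m|\right),
\label{gen0}
\ee
where one expands in $q$ before summing over $m$. This term is $2\zeta(N-1)b_N(0)q^N$, which proves (\ref{mainN}) at $t=0$.

\section{Results at Finite Temperature}

We fix $\rho$ and study the Boltzmann weight $\exp[-\frac\pi2(\phi,M\phi)]$, which is that of (\ref{disc}) at $T=t(\rho)T_c$. We identify the plane with $\mathbb C$, label the sites $x_0,\dots,x_g$, and measure heights and potentials from their value at $x_0$. Let $M'$ be $M$ without the row and column of $x_0$. By Poisson summation the partition function is proportional to
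\be
\theta(\eta)=\sum_{n\in\mathbb Z^g}e^{i\pi n\cdot\Omega n+2\pi in\cdot\eta}\ ,\qquad\Omega=2iM'^{-1}\ .
\ee
Completing the square we find $\langle e^{s\Delta}\rangle=e^{s^2(Q,u)/2\pi}\,\theta(\eta-su/\pi)/\theta(\eta)$. So the averaged thermal variance of $\Delta$ is $(Q,u)/\pi$, and
\be
\overline{\langle e^{s\Delta}\rangle}=e^{s^2(Q,u)/2\pi}\,\Phi(su/\pi)\ ,\qquad
\Phi(w)=\int_{[0,1]^g}\frac{\theta(\eta+w)}{\theta(\eta)}\,\dd\eta=\Phi(-w)\ .
\label{Phi}
\ee
We will compute $\Phi$ exactly. The tools are classical: Rayleigh's multipole expansion \cite{ray}, the Fredholm determinant of a multiply connected domain \cite{sch}, and the theta function of its double \cite{fay}.

\paragraph{Multipoles.} Let $U$ be the complement of the discs in the Riemann sphere. Up to a constant, a holomorphic function on $U$ has the form
\be
f_a(z)=\sum_{y\in V}\sum_{m\ge1}\frac{a_{ym}}{\sqrt m}\left(\frac\rho{z-y}\right)^m .
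\ee
Near disc $x$ the terms with $y\ne x$ add up to a constant plus $\sum_{n\ge1}(\Gamma a)_{xn}\,n^{-1/2}((z-x)/\rho)^n$, where
\be
\Gamma_{xn,ym}=(-1)^n\frac{\sqrt{nm}}{n+m}\binom{n+m}n\left(\frac\rho{x-y}\right)^{n+m}\quad(x\ne y)\ ,\qquad\Gamma_{xn,xm}=0\ .
\label{Gamma}
\ee
This matrix is symmetric, so $\Gamma^*=\bar\Gamma$, and its entries decay exponentially in $n+m$. Green's formula gives $0\le\int_U|f_a'|^2=\pi(\|a\|^2-\|\Gamma a\|^2)$. Hence $\|\Gamma\|\le1$ for every radius below $\frac12$. The factor $\rho^{n+m}$ in (\ref{Gamma}) then implies, uniformly in $L$,
\be
\|\Gamma\|\le4\rho^2<1\ .
\label{norm}
\ee

\paragraph{The determinant.} Let $\Lambda$ multiply the multipoles of disc $j$ by $e^{2\pi iw_j}$, with $w_0=0$. We claim that
\be
\Phi(w)=\frac{\Xi(w)}{\Xi(0)}\ ,\qquad\Xi(w)=\det\left(1-\Lambda\bar\Gamma\Lambda^{-1}\Gamma\right).
\label{detT}
\ee
We prove this in four steps, by showing that $\Phi$ and $\Xi$ have the same zeros.

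{\em Step 1.} Glue $U$ to its mirror image along the circles, to obtain a compact Riemann surface of genus $g$. Let $h_i$ be the harmonic measure of circle $i$. The holomorphic forms $*\dd h_i-i\,\dd h_i$ are real along the circles and extend by reflection. Their periods on the circles $j=1,\dots,g$ are $M_{ij}$. Their periods on the dual cycles, which go from circle $j$ to circle $0$ in $U$ and return in the mirror, are $2i\delta_{ij}$. So the normalized differentials $\omega_i$ have period matrix $\Omega$, and $\theta$ is the Riemann theta function of the surface.

Fix $z_0$ on circle $0$ and let ${\cal A}(z)=\int_{z_0}^z\omega$. Since $\theta(0)\ne0$, Riemann's theorem says that $\theta({\cal A}(z))$ has exactly $g$ zeros $z_1,\dots,z_g$, and that at these points
\[
\eta({\bf z})\equiv{\cal A}(z_1)+\dots+{\cal A}(z_g)+{\cal K}
\]
vanishes modulo periods, ${\cal K}$ being the vector of Riemann constants.

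On circle $j\ge1$ we have ${\cal A}=y-\Omega{\bf e}_j/2$ with $y$ real. There $e^{-i\pi y_j}\theta({\cal A})$ is real and changes sign after one turn, so each of these circles carries one zero. Now let each $z_j$ move on circle $j$. Since the $\omega_i$ are real there, $\eta({\bf z})$ stays in $\mathbb R^g/\mathbb Z^g$. This map between tori has degree one, because $\oint_j\omega_i=\delta_{ij}$. Therefore
\be
\Phi(w)=\oint_1\cdots\oint_g\Psi_w\ ,\qquad\Psi_w({\bf z})=\frac{\theta(\eta({\bf z})+w)}{\theta(\eta({\bf z}))}\,\det\omega_i(z_j)\ .
\label{Psi}
\ee

{\em Step 2.} Let $H_w$ be the space of differentials with at most a simple pole at $z_0$, with multiplier $1$ around the circles and $e^{-2\pi iw_j}$ along the dual cycles. They are the sections of a line bundle of degree $2g-1$, so by Riemann-Roch $\dim H_w=g$ for every $w\in\mathbb C^g$. An element of $H_w$ is a pair of forms on $U$,
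\begin{align*}
\alpha&=\dd\Big[f_a(z)+\sum_j\xi_j\log(z-x_j)+\xi\log(z-z_0)\Big],\\
\beta&=\dd\Big[\tilde f_{\tilde a}(z)+\sum_j\tilde\xi_j\log(\bar z-\bar x_j)+\xi\log(\bar z-\bar z_0)\Big],
\end{align*}
such that $\alpha=e^{2\pi iw_j}\beta$ along circle $j$. Here $\tilde f$ is defined like $f$, with $\bar z-\bar y$ in place of $z-y$.

The singular terms cancel in this condition, because $2\,\dd\arg(z-z_0)=\dd\arg(z-x_0)$ on circle $0$. The constant Fourier modes give $\xi_j=-e^{2\pi iw_j}\tilde\xi_j$ for $j\ge1$, and $\xi_0+\tilde\xi_0+\xi=0$. Regularity at infinity gives $\sum\xi_j=\sum\tilde\xi_j=-\xi$. These equations express all the residues through $\vec\xi=(\xi_1,\dots,\xi_g)$. The other modes say that
\[
a-\Lambda\bar\Gamma\tilde a\qquad\mbox{and}\qquad\tilde a-\Lambda^{-1}\Gamma a
\]
equal certain linear functions of $\vec\xi$, entire in $w$ and exponentially decaying in $n$. Square summable solutions decay exponentially, and hence define forms analytic up to the circles.

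Thus $H_w$ is the kernel of a Fredholm operator ${\cal F}_w(a,\tilde a,\vec\xi)$ of index $g$. The kernel has dimension $g$, so ${\cal F}_w$ is onto. Near a given $w$ choose a bounded linear map $\lambda$ into $\mathbb C^g$ for which $({\cal F}_w,\lambda)$ is invertible. Then $s_i=({\cal F}_w,\lambda)^{-1}(0,{\bf e}_i)$ is a basis of $H_w$, holomorphic in $w$. The operator $({\cal F}_w,\vec\xi)$ is block triangular, with determinant $\Xi(w)$. The operator $({\cal F}_w,\vec\xi)({\cal F}_w,\lambda)^{-1}$ is also block triangular, with determinant $\det\xi_j(s_i)$. Hence
\be
\Xi(w)=\det({\cal F}_w,\lambda)\,\det\xi_j(s_i)\ .
\label{Xi}
\ee

{\em Step 3.} Fix generic $z_2,\dots,z_g$ on the surface. By Riemann's vanishing theorem, the zeros of $\theta(\eta({\bf z}))$ in the variable $z_1$ are $z_0$ and the $g-1$ zeros of $\det\omega_i(z_j)$ other than $z_2,\dots,z_g$. So in the variable $z_1$ the form $\Psi_w$ belongs to $H_w$ and vanishes at $z_2,\dots,z_g$. These conditions determine it up to a factor, and $\det s_i(z_j)$ satisfies them too.

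By symmetry the ratio $\Psi_w/\det s_i(z_j)$ depends only on $w$. It is holomorphic and nonzero, since for no $w$ does either expression vanish identically in ${\bf z}$. We integrate as in (\ref{Psi}), using $\oint_js_i=-2\pi i\,\xi_j(s_i)$, and compare with (\ref{Xi}). We find that $\Phi/\Xi$ is entire and has no zeros.

{\em Step 4.} Both $\Phi$ and $\Xi$ are bounded by $\exp O(1+|w|^2)$. For $\Xi$ this holds because the $n$-th singular value of $\Lambda\bar\Gamma\Lambda^{-1}\Gamma$ is at most $e^{O(1+|w|)-cn}$, with $c>0$. By Hadamard's theorem, on any complex line through the origin $\Phi/\Xi$ is the exponential of a quadratic polynomial. The function $\Xi$ is even, as one sees by transposition. On a line of integer direction the ratio is then even and periodic, and hence constant. Such lines are dense in $\mathbb R^g$ and $\Phi(0)=1$, so (\ref{detT}) follows.

\paragraph{Long wavelengths.} On the infinite lattice $\Gamma$ is a convolution, whose symbol $\Gamma(k)$ acts on the index $n$. Write $k=k_1+ik_2$ and $S=\bar k/k$, and let ${\sf P}$ project on $n=1$. Then, in trace norm and for all derivatives,
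\be
\|\partial^\gamma(\Gamma-\Gamma_\infty)(k)\|\lesssim|k|^{1/2-|\gamma|}\ ,\qquad\Gamma_\infty(k)=\Gamma_0+\pi\rho^2S\,{\sf P}\ .
\label{symb}
\ee
Indeed, by Poisson summation the entry $-\rho^2/x^2$ gives $\pi\rho^2S$ plus a smooth function, which vanishes at $k=0$ by the square symmetry. The other entries form a kernel whose derivatives of order $j\ge0$ are $O(|x|^{-3-j})$. By summation by parts, its dyadic piece at $|x|\sim R$ contributes $O(R^{|\gamma|-1}(1+R|k|)^{-J})$ to $\partial^\gamma\Gamma$, for any $J$. Summing over $R$ gives (\ref{symb}).

The constant matrix $\Gamma_0$ is built from the lattice sums $\sum_{x\ne0}x^{-n-m}$. It is real, and its entries vanish unless $4$ divides $n+m$. Define
\[
{\cal G}=\begin{pmatrix}0&\bar\Gamma\\ \Gamma&0\end{pmatrix},\qquad
{\cal S}=\begin{pmatrix}0&\bar S\\ S&0\end{pmatrix},\qquad
\mu=\pi\rho^2\left[(1-\Gamma_0^2)^{-1}\right]_{11}\ .
\]
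Odd powers of $\Gamma_0$ have no $(1,1)$ entry, so taking the Schur complement we obtain
\be
\pi\rho^2\,{\sf P}(1\pm{\cal G}_\infty)^{-1}{\sf P}=\mu\,(1\pm\mu{\cal S})^{-1}\ .
\label{schur}
\ee
By (\ref{norm}) the left side is positive definite, and so $0<\mu<1$.

The potential of the charges $Q$ is $h=-\frac1{2\pi}\sum_yQ_y\log|z-y|+{\rm Re}\,f_a$. Let $W_{xn,y}=(\rho/(y-x))^n/(2\pi\sqrt n)$ for $x\ne y$ and $W_{xn,x}=0$, and form the columns ${\bf W}=(\bar W,W)$ and ${\bf a}=(a,\bar a)$. Requiring $h$ to be constant on each circle, and then averaging it over the circle, we get
\be
(1+{\cal G})\,{\bf a}=-{\bf W}Q\ ,\qquad u=G_0Q+\pi{\bf W}^*{\bf a}\ ,
\label{ray}
\ee
where $G_0(x)=-\frac1{2\pi}\log\max(|x|,\rho)$.

As above, $G_0(k)=|k|^{-2}+O(1)$ and $W_n(k)=i\rho\,\delta_{n1}/k+O(1)$, the last remainder having gradient $O(1/|k|)$. The vector $(1/\bar k,1/k)$ is fixed by ${\cal S}$. So (\ref{symb})--(\ref{ray}) give (\ref{uhat}), with
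\be
G_*=1-\frac{2\mu}{1+\mu}=\frac{1-\mu}{1+\mu}\equiv t(\rho)\ .
\ee
The averaged thermal variance is then $(t/\pi^2)\log r+O(1)$. This is the value $(T/\kappa\pi)\log r$ that characterizes a surface of stiffness $\kappa$ at $T=tT_c$.

The function $t(\rho)$ is continuous and tends to $1$ as $\rho\to0$. Integrating $|\nabla h|^2$ along the horizontal and vertical segments that join neighboring discs gives
\[
(\phi,M\phi)\ge\int_{-\rho}^\rho\frac{\dd y}{1-2\sqrt{\rho^2-y^2}}\ \sum_{<xx'>}(\phi_x-\phi_{x'})^2\ .
\]
So $1/t$ is at least this integral, which diverges as $\rho\to\frac12$. Every $t\in(0,1)$ is therefore attained.

\paragraph{The limit $L\to\infty$.} Put $\Gamma_s=e^{-2isu}\Gamma e^{2isu}$. Differentiating (\ref{detT}) we find
\be
\frac\dd{\dd s}\log\Phi(su/\pi)=-2i\tr\left([u,\bar\Gamma]\;\Gamma_s(1-\bar\Gamma\Gamma_s)^{-1}\right).
\label{deriv}
\ee
The factor after the commutator is the lower left block of $(1-{\cal G})^{-1}$, with $\Gamma$ replaced by $\Gamma_s$. For $N\ge2$ the coefficient of $s^{N-1}$ is thus a finite sum of traces. Each contains blocks of $(1-{\cal G})^{-1}$ and at least two iterated commutators of $u$ with $\Gamma$ or $\bar\Gamma$. By (\ref{norm}) the resolvents are uniformly bounded and converge strongly. It remains to check that the commutators converge in Hilbert-Schmidt norm.

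At fixed ${\bf r}$, the infinite volume solution ${\bf a}(k)$ of (\ref{ray}) is bounded and has gradient $O(1/|k|)$. So $\int_k\|{\bf a}(k+p)-{\bf a}(k)\|^2=O(|p|)$. Averaging over $|p|\le1/L$ shows that the squared norm of ${\bf a}$ outside $V$ is $O(1/L)$. The finite volume equation is the compression of the infinite one, so (\ref{norm}) gives $\|{\bf a}_L-{\bf a}\|^2=O(1/L)$. As $\nabla{\bf W}^*$ is bounded, (\ref{conv}) holds here too.

For any function $f$ on $V$, both $\max(f_x-f_y)^2$ and $\sum_{x\ne y}(f_x-f_y)^2/|x-y|^4$ are $O(\|\nabla f\|^2\log L)$. For $f=u_L-u$ both tend to zero, and for $f=u$ on the whole lattice both are finite, by (\ref{uhat}). The commutators have blocks $(u_x-u_y)^j\Gamma_{xy}$, with $\Gamma_{xy}=O(|x-y|^{-2})$, so they converge as required.

\paragraph{The cumulants.} At second order (\ref{Phi}) and (\ref{deriv}) give
\be
C=\frac{(Q,u)}\pi+4\tr\left([u,\Gamma]^*\,(1-\Gamma\bar\Gamma)^{-1}\,[u,\Gamma]\,(1-\bar\Gamma\Gamma)^{-1}\right).
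\ee
A commutator with $e^{ip\cdot x}$ replaces $\Gamma(k)$ by $\Gamma(k)-\Gamma(k+p)$. We have $|S(k)-S(k+p)|=2|k\times p|/(|k||k+p|)$, and by (\ref{schur}) each resolvent, together with one factor $\pi\rho^2$, gives $\mu/(1-\mu^2)$. So (\ref{symb}) implies (\ref{hyp2}), with
\[
\lambda=\frac{16\mu^2}{(1-\mu^2)^2}=\left(\frac1t-t\right)^2 .
\]
Since $G_*=t$, part (i) of the Lemma proves (\ref{main2}).

For $N\ge4$ the iterated commutators give iterated finite differences of the symbols. We bound the differences with $|p_a|\le\delta/2N$ by derivatives, using (\ref{symb}), and the others by the triangle inequality. This proves (\ref{hypN}), and part (ii) of the Lemma applies.

In $F_\infty$ only the term $\pi\rho^2S{\sf P}$ survives in the differences, so every resolvent stands between two projectors. By (\ref{schur}), $Y$ can then be computed from (\ref{deriv}) with the substitutions
\[
\Gamma\to\mu S\ ,\qquad u\to-\frac t{2\pi}\log|x|\ ,
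\]
acting on $L^2(\mathbb R^2)$. To identify the momentum integrals with these commutators, restrict them to $\epsilon<|p_a|<1/\epsilon$. The corresponding potentials have radial derivative $O(1/|x|)$, uniformly in $\epsilon$. The commutators are thus dominated by the kernels $|\log(|x|/|y|)|^j/|x-y|^2$, which are integrable on the cylinder. Dominated convergence removes the cutoff, by this bound in $x$ space and by (\ref{dom}) in $k$ space.

We diagonalize these operators with the functions $|x|^{z-1}e^{im\vartheta}$, $z=i\nu$, whose Fourier transforms have the same form. Since $S\bar\partial=\partial$,
\[
S:\ |x|^{z-1}e^{i(m+1)\vartheta}\mapsto S_m(z)\,|x|^{z-1}e^{i(m-1)\vartheta}\ ,\qquad S_m(z)=\frac{z+m}{z-m}\ ,
\]
and $\bar S=S^{-1}$. A commutator with $\log|x|$ is a derivative in $z$. For $s=2\pi iq$, conjugation by $e^{2isu}=|x|^{2tq}$ shifts $z$ by $2tq$.

As in section 4, $Y$ is the value at the origin of a convolution on the cylinder. The factor $[u,\bar S]$ has an integrable kernel. The rest contains $N-1\ge3$ commutators and has an integrable symbol, of size $O((1+|m|+|\nu|)^{1-N})$. So $Y$ is $\sum_m\int\dd\nu/2\pi$ of the product of the symbols. We integrate (\ref{deriv}) in $s$ and, for each $m$, shift the contour in $z$. The analogue of (\ref{gen0}) is
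\begin{align}
&\sum_{m\ne0}\int\frac{\dd\nu}{2\pi}\log\frac{1-\mu^2S_m(i\nu+tq)/S_m(i\nu-tq)}{1-\mu^2}\nonumber\\
&\qquad=\sum_{m\ne0}\int\frac{\dd\nu}{2\pi}\log\frac{\nu^2+(m-q)(m-t^2q)}{\nu^2+(m-tq)^2}\nonumber\\
&\qquad=\sum_{m\ne0}\left(\sqrt{(m-q)(m-t^2q)}-|m-tq|\right),
\end{align}
where we used $(1+\mu^2)/(1-\mu^2)=(1+t^2)/2t$. For even $N\ge4$ the term of order $q^N$ is $2\zeta(N-1)b_N(t)q^N$. Multiplying by $2\log r$ gives (\ref{mainN}), and the proof of the Theorem is complete.

\section{Conclusions}

We have proved that the ground state of the {\sc ddg} is super-rough, with $A=\frac12$, and that its non-Gaussian behavior persists at all distances in the logarithmic form observed in \cite{cmr}. For the couplings (\ref{disc}) the same holds in the whole low temperature phase, with
\be
A=\frac12\left(1-\frac{T^2}{T_c^2}\right)^2=2\tau^2-2\tau^3+\frac{\tau^4}2\ .
\ee
This is the expression guessed in \cite{per}, and its first two terms are the two loop result. For even $N\ge4$ one has $b_N=-\frac12\tau^2[1-(N-1)\tau+O(\tau^2)]$, so (\ref{mainN}) reproduces (\ref{lrw}) and extends it to all orders. These are independent checks, since the RG was not used in the derivation.

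We have not proved the formulae for the nearest neighbor model at $T>0$, nor for the {\sc rpsg}. There they are predictions, which rest on universality. At $\kappa=2$ and $T=0.45$, equation (\ref{Dr}) gives $D\simeq1.3\times10^{-3}\log r$, while the leading order (\ref{lrw}) gives $3.2\times10^{-3}\log r$. The fit of \cite{cmr}, made at distances $r\le45$, corresponds to $1.8\times10^{-3}\log r$.

\begin{thebibliography}{99}
\bibitem{co} J. L. Cardy and S. Ostlund, Phys. Rev. B {\bf 25}, 6899 (1982).
\bibitem{ton} J. Toner and D. P. DiVincenzo, Phys. Rev. B {\bf 41}, 632 (1990).
\bibitem{hwa} T. Hwa and D. S. Fisher, Phys. Rev. Lett. {\bf 72}, 2466 (1994).
\bibitem{gia} T. Giamarchi and P. Le Doussal, Phys. Rev. B {\bf 52}, 1242 (1995).
\bibitem{mar} E. Marinari, R. Monasson and J. J. Ruiz-Lorenzo, J. Phys. A {\bf 28}, 3975 (1995).
\bibitem{cmr} B. Coluzzi, E. Marinari and J. J. Ruiz-Lorenzo, cond-mat/9612144.
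\bibitem{gs} C. Garban and A. Sep\'ulveda, arXiv:2002.12284.
\bibitem{dhp} P. Dario, M. Harel and R. Peled, arXiv:2101.02199.
\bibitem{cld} D. Carpentier and P. Le Doussal, Phys. Rev. B {\bf 55}, 12128 (1997).
\bibitem{per} A. Perret, Z. Ristivojevic, P. Le Doussal, G. Schehr and K. J. Wiese, Phys. Rev. Lett. {\bf 109}, 157205 (2012).
\bibitem{rlw} Z. Ristivojevic, P. Le Doussal and K. J. Wiese, Phys. Rev. B {\bf 86}, 054201 (2012).
\bibitem{zms} C. Zeng, A. A. Middleton and Y. Shapir, Phys. Rev. Lett. {\bf 77}, 3204 (1996).
\bibitem{rb} H. Rieger and U. Blasum, Phys. Rev. B {\bf 55}, R7394 (1997).
\bibitem{sksr} K. Schwarz, A. Karrenbauer, G. Schehr and H. Rieger, J. Stat. Mech. P08022 (2009).
\bibitem{lds} P. Le Doussal and G. Schehr, Phys. Rev. B {\bf 75}, 184401 (2007).
\bibitem{lrw} P. Le Doussal, Z. Ristivojevic and K. J. Wiese, Phys. Rev. B {\bf 87}, 214201 (2013).
\bibitem{bhn} R. Bacher, P. de la Harpe and T. Nagnibeda, Bull. Soc. Math. France {\bf 125}, 167 (1997).
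\bibitem{abks} Y. An, M. Baker, G. Kuperberg and F. Shokrieh, Forum Math. Sigma {\bf 2}, e24 (2014).
\bibitem{yuen} C. H. Yuen, J. Combin. Theory A {\bf 152}, 159 (2017).
\bibitem{djs} R. de Jong and F. Shokrieh, arXiv:1810.02639.
\bibitem{ray} Lord Rayleigh, Phil. Mag. {\bf 34}, 481 (1892).
\bibitem{sch} M. Schiffer, Pacific J. Math. {\bf 9}, 211 (1959).
\bibitem{fay} J. D. Fay, {\em Theta Functions on Riemann Surfaces}, Lecture Notes in Mathematics 352 (Springer, 1973).
\end{thebibliography}

\end{document}
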